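# An Ichino formula for the symmetric cube L-function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let π be a cuspidal representation of PGL(2) over a number field containing the cube roots of unity. We prove that the squared period of π against two cubic theta functions equals L(1/2, sym³π)/8L(1, Ad π) times local integrals of matrix coefficients. We also prove that the local integral is non-zero exactly when the local symmetric cube root number is +1. This proves the identity conjectured by Hoffstein, Jung and Lee, and the conjecture of Cai, Fan and She for the cubic cover of PGL(2). It also gives the converse to the theorem of Ginzburg, Jiang and Rallis.

## 1. Introduction

Let $F\supset\mu_3$ be a number field, $G=\mathrm{PGL}_2$ and $[G]=G(F)\backslash G(\mathbb A)$. Let $\Theta=\otimes\Theta_v$ be the theta representation of the threefold cover of $G$ (see §2). For a cuspidal representation $\pi$ of $G(\mathbb A)$, put
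$$\mathcal P(\phi,\theta_1,\theta_2)=\int_{[G]}\phi\,\theta_1\overline{\theta_2}\,dg\qquad(\phi\in\pi,\ \theta_i\in\Theta).$$

### Previous results

- Ginzburg, Jiang and Rallis [GJR] proved that $\mathcal P\ne0$ implies $L(\frac12,\mathrm{sym}^3\pi)\neq0$. They raised the possibility of a converse and of an exact formula.
- Hoffstein, Jung and Lee [HJL] used this to find infinitely many non-zero central values over $\mathbb Q(\sqrt{-3})$. They conjectured that $|\langle\phi,|\theta|^2\rangle|^2=c_\phi\Lambda(\frac12,\mathrm{sym}^3\phi)/\Lambda(1,\mathrm{sym}^2\phi)$, with $c_\phi$ determined by local data at 3.
- Cai, Fan and She [CFS] formulated a precise conjecture of Ichino–Ikeda type, with an unspecified rational constant and a non-vanishing criterion. They proved its analogue for Eisenstein series and computed the unramified local integral. They also proved Theorem 2 below for $v\nmid3$, and the corresponding multiplicity formula at $v\mid 3$ for non-supercuspidal $\pi_v$.

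The cuspidal formula and the converse remained open. Ichino's formula [Ic] gives only the product $L(\frac12,\mathrm{sym}^3\pi)L(\frac12,\pi)^2$. The recent work of Huang and Södergren [HS] evaluates a spectral average of central values over $\mathbb Q$, not individual values.

### New results

Let $dg=\prod dg_v$ be the Tamagawa measure. Factor the Petersson products on $\pi$ and $\Theta$ into local ones, and put
$$I_v=\int_{G(F_v)}\langle g\phi_v,\phi_v\rangle\langle g\theta_{1,v},\theta_{1,v}\rangle\overline{\langle g\theta_{2,v},\theta_{2,v}\rangle}\,dg_v .$$
We write $\Lambda$ for the product of the local $L$-factors over all places.

**Theorem 1.** *For every cuspidal $\pi$ and all $K$-finite pure tensors $\phi\in\pi$ and $\theta_1,\theta_2\in\Theta$,*
$$|\mathcal P(\phi,\theta_1,\theta_2)|^2=\frac18\,\frac{\Lambda(\frac12,\mathrm{sym}^3\pi)}{\Lambda(1,\mathrm{Ad}\,\pi)}\prod_v\frac{L(1,\mathrm{Ad}\,\pi_v)}{L(\frac12,\mathrm{sym}^3\pi_v)}\,I_v .$$
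*Almost all factors of the product equal $\mathrm{vol}\,G(\mathcal O_v)$.*

**Theorem 2.** *At every place $v$, the form $I_v$ is not identically zero if and only if $\varepsilon(\frac12,\mathrm{sym}^3\pi_v)=1$.*

**Corollary 3.** *The period $\mathcal P$ is not identically zero if and only if $L(\frac12,\mathrm{sym}^3\pi)\ne0$ and $\varepsilon(\frac12,\mathrm{sym}^3\pi_v)=1$ for all $v$.*

**Corollary 4.** *Let $F=\mathbb Q(\sqrt{-3})$, let $\theta$ be Patterson's cubic theta function, and let $\phi$ be a Hecke–Maass cusp form on $\Gamma(3)\backslash\mathbb H^3$. Use the invariant probability measure and the gamma factor $2(2\pi)^{-s}\Gamma(s)$. Then*
$$\frac{|\langle\phi,|\theta|^2\rangle|^2}{\langle\phi,\phi\rangle\langle\theta,\theta\rangle^2}=c_\phi\,\frac{\pi^2}{6\sqrt3\,\zeta_F(2)}\,\frac{\Lambda(\frac12,\mathrm{sym}^3\phi)}{\Lambda(1,\mathrm{sym}^2\phi)},$$
*where $c_\phi\ge0$ depends only on the local component of $\phi$ at $\sqrt{-3}$. If $\phi$ is invariant under $\mathrm{PGL}_2(\mathcal O_F)$, then $c_\phi=1$.*

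The conjecture in [HJL] also asserts that $c_\phi\ne0$. That clause needs amending: by Theorem 2, $c_\phi=0$ when the component at $\sqrt{-3}$ is Steinberg. We work on the one Kazhdan–Patterson cover that descends to $\mathrm{PGL}_2$. The conjecture in [CFS] is also stated for its two twists by the determinant, which we do not treat.

### Method

The period $\mathcal P$ is the residue at $x=1/6$ of a Rankin–Selberg integral with no Euler product. We embed this integral in a double Dirichlet series that has three polar lines through $(x,y)=(\frac16,\frac16)$.

- The residue along $x=\frac16$ has a double pole at this point, with coefficient proportional to $|\mathcal P|^2$.
- The residue along $y+2x=\frac12$ has a double pole with coefficient proportional to $L(\frac12,\mathrm{sym}^3\pi)$.
- The pole along $y=\frac16$ comes from sextic Gauss sums and is only simple. This forces the two double poles to cancel.

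Series of this kind, with symmetric cube residues and a Hasse–Davenport link to the sixfold cover, were introduced by Brubaker, Friedberg and Hoffstein [BFH]. We construct ours from scratch, together with the Rankin–Selberg functional equation that we need. Its denominator was suggested by the arithmetic root systems of Heckenberger, which Sawin and Whitehead have related to multiple Dirichlet series.

## 2. Notation and standard facts

**The cover.** Take the cubic cover of $\mathrm{GL}_2$ in [KP] with twisting parameter 2. The scalars lift to a central subgroup, and $\tilde G$ is the quotient by it. The standard lifts $\mathbf n(b),\bar{\mathbf n}(b),\mathbf w$ and $\mathbf a(c)=\mathrm{diag}(c,1)$ satisfy
$$\mathbf a(c)\mathbf a(c')=(c,c')_v\mathbf a(cc'),\quad \mathbf w\mathbf a(c)\mathbf w^{-1}=\mathbf a(c^{-1}),\quad \mathbf w\mathbf n(b)=\mathbf n(-b^{-1})\mathbf a(b^{-2})\bar{\mathbf n}(b^{-1}).\tag{2.1}$$
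Here $(\,,)_v$ is the cubic Hilbert symbol, normalized so that (2.1) holds. The cover splits compatibly over $G(F)$, and over $K_v=G(\mathcal O_v)$ for $v\nmid3\infty$.

Fix a non-trivial character $\psi$ of $F\backslash\mathbb A$. Use self-dual measures, $d^\times c=dc/|c|$, and $dg_v=|c|^{-1}db\,d^\times c\,db'$ for $g=\mathbf n(b)\mathbf a(c)\mathbf w\mathbf n(b')$. Integration over $B\backslash G$ means integration in $b'$. For unramified $\psi_v$ we have $\mathrm{vol}\,K_v=\zeta_v(2)^{-1}$.

**Eisenstein series** ([KP, Ch. II], [MW]). Let $\mathcal V_v(x)$ be the space of smooth anti-genuine functions with $f(\mathbf n(b)\mathbf a(c^3)g)=|c^3|^{1/2+x}f(g)$. For $v\nmid3\infty$, let $f^\circ$ be the element supported on $N\mathbf a(F_v^{\times3})K_v\mu_3$ and equal to 1 on $K_v$.

The operator $M_vf(g)=\int f(\mathbf w\mathbf n(b)g)\,db$ maps $\mathcal V_v(x)$ to $\mathcal V_v(-x)$. Its poles lie in $\{q_v^{6x}=1\}$ for finite $v$ and in $\frac12\mathbb Z_{\le0}$ for complex $v$. Also $M_vf^\circ=\frac{\zeta_v(6x)}{\zeta_v(6x+1)}f^\circ$.

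The series
$$E(g,f)=\sum_{\gamma\in N(F)\mathbf a(F^{\times3})\backslash G(F)}f(\gamma g)$$
is meromorphic in $x$ and satisfies $E(f)=E(Mf)$. Its only pole in $\Re x\ge0$ is a simple one at $x=1/6$. The residue vanishes if $M_vf_v=0$ there for some $v$. The residues form an irreducible square-integrable representation $\bar\Theta$, and $\Theta$ is its complex conjugate.

Each $\Theta_v$ has a unique Whittaker model. Its Whittaker functions and matrix coefficients are $O(|c|^{1/3})$ at $\mathbf a(c)$ as $c\to0$. Those of $\pi_v$ are $O(|c|^{3/8})$ by [BB]. Hence $I_v$ converges absolutely. The function $L(s,\mathrm{sym}^3\pi)$ is meromorphic, and regular at $s=1/2$ [KS].

**Unramified places.** Let $v\nmid3\infty$, with $\pi_v$ and $\psi_v$ unramified. Let $\alpha^{\pm1}$ be the Satake parameters, and put
$$t=q_v^{-1/2},\qquad \lambda_r=\frac{\alpha^{r+1}-\alpha^{-r-1}}{\alpha-\alpha^{-1}},\qquad \tau_{3r}=\tau_{3r+1}=t^{-r},\quad\tau_{3r+2}=0 .$$
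Let $\chi_a=(a,\cdot)_v$ and $\gamma_v(a)=\varepsilon(\frac12,\chi_a,\psi_v)$. Thus $\gamma_v(a)=1$ if $3\mid v(a)$, and otherwise it is a normalized cubic Gauss sum. Put $\beta_v(a)=\gamma_v(a)$ if $v(a)\equiv0,1 \pmod 3$, and $\beta_v(a)=\overline{\gamma_v(a)}$ if $v(a)\equiv2$. Then
$$\gamma_v(a^{-1})=\overline{\gamma_v(a)},\qquad \beta_v(\eta a)=(\eta,a)_v\beta_v(a)\quad\text{if }3\mid v(\eta).\tag{2.2}$$
We use $\bar\psi$-Whittaker functions $W$ for $\pi$ and $\psi$-Whittaker functions $W'$ for $\Theta$. For $r=v(c)\ge0$, the spherical ones are
$$W^\circ(\mathbf a(c))=t^r\lambda_r,\qquad W'^\circ(\mathbf a(c))=t^r\tau_r\beta_v(c),$$
the latter by [KP, Theorem I.4.2].

**The set $S$.** Write $\bar\theta_2=\mathrm{Res}_{x=1/6}E(f_x\otimes\bigotimes_{v\notin S}f^\circ)$, where $f_x\in\mathcal V_S(x)$ is a flat section. Take $S$ so large that:

- it contains the places dividing $6\infty$;
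- $\psi,\phi,\theta_1$ are unramified outside $S$;
- $\mathcal O_S$ is a principal ideal domain.

The Whittaker functions of $\phi$ and $\theta_1$ are then $W_S\otimes\bigotimes W^\circ$ and $W'_S\otimes\bigotimes W'^\circ$. Put
$$\mathcal A=F_S^\times/F_S^{\times3},\quad\mathcal U=\mathcal O_S^\times/\mathcal O_S^{\times3},\quad\mathcal R=(\mathcal O_S\smallsetminus0)/\mathcal O_S^{\times3},\quad\kappa=\mathrm{Res}_{s=1}\zeta^S(s).$$
Then $|\mathcal A|=9^{|S|}=|\mathcal U|^2$. For $m\in\mathcal R$, let $|m|$ be the norm of $m\mathcal O_S$.

Averaging over $\mathcal U$ does not change $E$, so we assume that $f_x$ is left invariant under $\mathbf a(\mathcal O_S^\times)$. Then so is $M_Sf_x$.

In §§2–8, global integrals and zeta integrals use measures rescaled so that $\mathrm{vol}\,K_v=\mathrm{vol}\,\mathcal O_v^\times=1$ for $v\notin S$. Thus $\mathrm{vol}[G]=2\zeta^S(2)$ and $\mathrm{vol}(F^\times\backslash\mathbb A^1)=\kappa$.

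**Zeta integrals.** For $f\in\mathcal V_v(x)$ and $a\in F_v^\times/F_v^{\times3}$, put
$$f(a;g)=|a|^{1/2+x}f(\mathbf a(a)^{-1}g),\qquad \Psi_v(a;W\otimes W'\otimes f)=\int_{N\backslash G}W(g)W'(g)f(a;g)\,dg .$$
The integral converges absolutely for $\Re x>-1/5$. Write $\Psi_S(a;f)$ for its analogue over $F_S$, formed with $W_S$ and $W_S'$. Unfolding gives, for any $\phi\in\pi$ and $\theta\in\Theta$ with factorizable data and for $\Re x$ large,
$$\int_{[G]}\phi\,\theta\,E(f)\,dg=\sum_{a\in F^\times/F^{\times3}}\Psi_S(a)\prod_{v\notin S}\Psi_v(a).\tag{2.3}$$
If $f$ is left $\mathbf a(\mathcal O_S^\times)$-invariant, then by (2.1) the function $\Phi=\Psi_S(\cdot\,;f)$ satisfies
$$\Phi(\eta a)=(\eta,a)_S\,\Phi(a)\qquad(\eta\in\mathcal O_S^\times).\tag{2.4}$$

## 3. Inner products

Put $\langle W_1,W_2\rangle=\int (W_1\overline{W_2})(\mathbf a(c))\,d^\times c$. For $f'\in\mathcal V_S(-\frac16)$ and $f\in\mathcal V_S(\frac16)$, put
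$$\{f'(g),f(h)\}=\sum_{a\in\mathcal A}f'(a;g)\overline{f(a;h)},\qquad\langle f',f\rangle=\int_{B\backslash G}\{f'(h),f(h)\}\,dh .$$
The bracket is multiplied by $|c|$ when $g$ and $h$ are both multiplied on the left by $\mathbf a(c)$.

**Lemma 3.1.** *For $g\in\tilde G_S$ and $f=f_{1/6}$,*
$$\langle g\phi,\phi\rangle=2L^S(1,\mathrm{Ad}\,\pi)\langle gW_S,W_S\rangle,\qquad\langle g\theta_1,\theta_1\rangle=2\zeta^S(2)\langle gW'_S,W'_S\rangle,$$
$$\langle g\bar\theta_2,\bar\theta_2\rangle=\frac{\kappa^2}{6\zeta^S(2)}\langle gM_Sf,f\rangle .$$

*Proof.* The first two formulas come from the Rankin–Selberg method, in Zagier's form [Za] for $\theta_1$. An ordinary Eisenstein series with section $\varphi$ at $S$ has residue $\kappa(2\zeta^S(2))^{-1}\int_{B\backslash G}\varphi$ at $s=1$. The unramified factors are
$$\sum_r\lambda_r^2q^{-rs}=\frac{\zeta_v(s)L_v(s,\mathrm{Ad})}{\zeta_v(2s)},\qquad\sum_r\tau_r^2q^{-rs}=\frac{\zeta_v(s)\zeta_v(3s-1)}{\zeta_v(2s)}.\tag{3.1}$$
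Comparing residues gives both formulas.

For the third, $E(f)$ is the usual Eisenstein series of the global section $\tilde f=\sum_{a\in F^\times/F^{\times3}}f(\mathbf a(a)\,\cdot)$, which equals $|\mathcal U|f$ on $\tilde G_S$. By the Maass–Selberg relation, the inner product is the residue of $\int_{F^\times\backslash\mathbb A^1\times K}(gM\tilde f)\overline{\tilde f}$. The places outside $S$ contribute $\kappa/6\zeta^S(2)$. The integral over $F^\times\backslash\mathbb A^1$ is $\kappa$ times the average over $\mathcal A$, and $|\mathcal U|^2=|\mathcal A|$. ∎

The next lemma adapts [MV, Lemma 3.4.2]; compare [CFS].

**Lemma 3.2.** *For $f'\in\mathcal V_S(-\frac16)$ and $f\in\mathcal V_S(\frac16)$,*
$$\int_{G_S}\langle gW_S,W_S\rangle\langle gW'_S,W'_S\rangle\langle gf',f\rangle\,dg=\sum_{a\in\mathcal A}\Psi_S(a;f')\overline{\Psi_S(a;f)} .$$

*Proof.* Insert the integral defining $\langle gf',f\rangle$. The double integral converges absolutely, since $\frac38+\frac13+\frac13>1$. Substitute $g=h^{-1}\mathbf n(b)\mathbf a(c)h'$ with $h,h'\in B\backslash G$, and write $\mathbf W=W_SW'_S$. By Parseval's identity, the integral in $b$ of the first two matrix coefficients is
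$$\int\mathbf W(\mathbf a(c')\mathbf a(c)h')\,\overline{\mathbf W(\mathbf a(c')h)}\,|c'|^{-1}d^\times c' .$$
Also
$$\{f'(\mathbf a(c)h'),f(h)\}=|c'|^{-1}\{f'(\mathbf a(c')\mathbf a(c)h'),f(\mathbf a(c')h)\}.$$
The remaining integral converges absolutely. In the variables $(cc',h')$ and $(c',h)$ it separates into the right side. ∎

The same proof applies with the roles permuted. Let $\chi$ be a unitary character. Let $\varphi$ and $\varphi'$ lie in the ordinary principal series that transform under $\mathbf a(c)$ by $\chi(c)|c|^s$ and $\chi(c)|c|^{1-\bar s}$. For $\frac13<\Re s<\frac23$ and Whittaker functions $W_i'$ of $\Theta_v$,
$$\int_{G}\langle g\varphi,\varphi'\rangle\langle gW'_1,W'_3\rangle\overline{\langle gW'_2,W'_4\rangle}\,dg_v=\int_{N\backslash G}\varphi W'_1\overline{W'_2}\cdot\overline{\int_{N\backslash G}\varphi'W'_3\overline{W'_4}} .\tag{3.2}$$

In particular, let $\phi_v$ be a spherical unit vector, and let $\theta_{1,v}=\theta_{2,v}$ correspond to a unit vector $W'$. Then
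$$I_v=o_v\frac{\zeta_v(1)}{\zeta_v(2)}\,r_v(s)r_v(1-s),\qquad r_v(s)=\int_{K_v}\!\int|W'(\mathbf a(c)k)|^2|c|^{s-1}d^\times c\,dk .\tag{3.3}$$
Here $dk$ has mass 1. The constant $o_v$ is $\mathrm{vol}\,\mathcal O_v$ for finite $v$, and is 1 for complex $v$ with the standard character.

For unramified data, (3.1) shows that $r_v$ equals
$$r_v^\circ(s)=\frac{\zeta_v(s)\zeta_v(3s-1)}{\zeta_v(1)\zeta_v(2s)}.$$
We recover the computation of [CFS]:
$$I_v=\frac{L(\frac12,\mathrm{sym}^3\pi_v)}{\zeta_v(2)L(1,\mathrm{Ad}\,\pi_v)} .\tag{3.4}$$

## 4. A rational function

In this section $t,\alpha,u,z$ are indeterminates. Later $u=q_v^{-x}$ and $z=q_v^{-y}$. Put
$$T=t^2,\quad U=u^3,\quad Z=t^3z^3,\quad\nu=U+U^{-1},\quad\lambda=\lambda_1,\quad\mu=\alpha^3+\alpha^{-3},$$
$$n=1-TU^2,\qquad Q=1-T\mu U+T^2U^2,\qquad\Sigma_i=\sum_{r\ge0}\lambda_{r+i}\tau_r(tu)^r .$$
Define
$$e_0=\Sigma_0,\qquad e_1=U^{-1}\Sigma_{-1}+TU\Sigma_1,\qquad e_2=Tu^{-4}n .$$
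Summing geometric series gives $Qe_0=p_0+tu^{-2}p_1$ and $Qe_1=p_2+tu^{-2}p_3$, where
$$p_0=1+T\lambda U,\quad p_1=\lambda U+TU^2,\quad p_2=T(\lambda_2+\lambda U+TU^2),\quad p_3=1+T\lambda U+T\lambda_2U^2 .$$
Since $p_0p_3-p_1p_2=nQ$,
$$\Pi\binom{e_0}{e_1}=n\binom{1}{tu^{-2}},\qquad\text{where }\ \Pi=\begin{pmatrix}p_3&-p_1\\-p_2&p_0\end{pmatrix}.\tag{4.1}$$

Next put
$$c_1=\lambda_2,\quad c_2=1+\alpha U+(\alpha U)^{-1},\quad c_3=1+U/\alpha+\alpha/U,\quad \sigma=c_1+c_2+c_3-2=\lambda_2+\lambda\nu,$$
$$R=1+\sigma Z+Z^2,\qquad R_+=(1+Z)R,\qquad P=Zc_1c_2c_3=Z\lambda_2(\sigma+\nu^2-2),$$
$$P'=Z(\sigma R-P)=\sigma Z(1+Z^2)+(\lambda\lambda_2\nu+\nu^2+2\lambda_2)Z^2,$$
and
$$\begin{aligned}A_0&=R_++T\big(Z(1+Z)P+P'\big),&B_0&=-P'-TZR_+,\\A_1&=-T\big((1+Z)P+P'+TZR_+\big),&B_1&=R_++TP',\end{aligned}$$
$$\Delta=(1-ZU^2)(1-ZU^{-2})\prod_{\pm,\pm}(1-Z\alpha^{\pm3}U^{\pm1}).$$
The local factor of our double Dirichlet series is
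$$H=\frac{(A_0+zA_1)e_0+(B_0+zB_1)e_1+z^2R_+e_2}{\Delta}.\tag{4.2}$$
Note that $A_i,B_i,R_+,\Delta$ are polynomials in $T,\lambda,\nu,Z$. So they are invariant under $U\mapsto U^{-1}$.

We use three coordinate systems:
$$(X_1,Y_1)=(tu,\ tzu^{-2}),\qquad(X_2,Y_2)=(tzu^{-1},\ tu^2z^{-1}),\qquad(X_3,Y_3)=(tuz^{-1},\ tz).$$

**Lemma 4.1.** *Write $Y=Y_1$.*

*(a) On $Z=U^2$, that is on $Y^3=1$, we have $\Delta H=R_+n(1+Y+Y^2)$.*

*(b) On $\alpha^3Z=U$, that is on $\alpha^3X_2^3=1$, we have*
$$\Delta H=\frac{R_+n}{1-T\alpha^3U}\Big[\Big(1-\frac TY\Big)(1+Y+Y^2)+\frac tY(1-Y^3)(\alpha X_2+\alpha^2X_2^2)\Big].$$

*Proof.* We have
$$R-Zc_2c_3=(1-ZU^2)(1-ZU^{-2}),\qquad R-Zc_1c_3=(1-Z\alpha^3/U)(1-ZU/\alpha^3).$$
Hence $P=Rc$ and $P'=R_+\delta$, where $(c,\delta)=(c_1,\lambda U)$ in case (a) and $(c,\delta)=(c_2,\ U/\alpha+\alpha^{-2})$ in case (b). Therefore
$$\begin{pmatrix}A_0&B_0\\A_1&B_1\end{pmatrix}=R_+\begin{pmatrix}1+T(Zc+\delta)&-\delta-TZ\\-T(c+\delta+TZ)&1+T\delta\end{pmatrix}.\tag{4.3}$$
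In case (a) this is $R_+\Pi$. In case (b), comparing the four entries shows that it is
$$\frac{R_+}{1-T\alpha^3U}\begin{pmatrix}1-T&-\alpha^{-2}(1-\alpha^3U)\\-T(\alpha U)^{-1}(1-\alpha^3U)&1-T\end{pmatrix}\Pi .$$
Now apply (4.1) and $z^2e_2=nY^2$. In case (b), use also $Y^{-3}=\alpha^3U$. ∎

Put $H_1=H$ and $L(X)=(1-\lambda X+X^2)^{-1}$. Let $H_1'$ be the part of $H_1$ whose $X_1$-exponents are divisible by 3, and define
$$H_2=\frac{1-Y_1}{1-Y_2}H_1'+\frac{Y_1}{t}(H_1-H_1').$$
Let $H_2'$ be the part of $H_2$ whose $Y_2$-exponents are divisible by 3, and define
$$H_3=\frac{L(X_3)}{L(X_2)}H_2'+\frac{X_2^2}{T}(H_2-H_2').$$
These parts are averages over an action of $\mu_3$, so they are rational functions.

**Lemma 4.2.** *Each $H_\ell$ is a power series $\sum_{i,j\ge0}h_\ell(i,j)X_\ell^iY_\ell^j$ with constant term 1. At an unramified place, $|h_\ell(i,j)|\le q^{O(i+j)}$. Moreover:*

1. *The coefficient of $X_1^i$ in $H_1$ is a polynomial in $Y_1$ of degree at most $i$, divided by $1-Y_1$ if $3\mid i$.*
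2. *The coefficient of $Y_2^j$ in $H_2$ is a polynomial in $X_2$ of degree at most $2j$, multiplied by $L(X_2)$ if $3\mid j$.*
3. *The coefficient of $X_3^i$ in $H_3$ is a polynomial in $Y_3$ of degree $O(i+1)$. For $i=0$ it is $1+Y_3$.*
4. *$h_1(i,j)=0$ unless $3\mid i$ or $j\equiv i-1\pmod3$. Also $h_2(i,j)=0$ unless $3\mid i$ or $3\mid j$.*

*Proof.* Since $Z=Y_1^3U^2$, the expressions $\Delta$ and $Q\Delta H$ are polynomials in $X_1,Y_1$ with constant term 1. The monomials $u^rz^j$ of $H$ have either $r,j\in\{0,1\}$ or $r\equiv j\equiv2$ modulo 3. As $i=r+2j$, this gives (4).

By Lemma 4.1(a), $(1-Y_1)H_1'$ and $H_1-H_1'$ have no pole on $Y_1^3=1$.

By Lemma 4.1(b), on $\alpha^3X_2^3=1$ the function $\Delta H_2$ is $1+\alpha X_2+\alpha^2X_2^2$ times a function of $U$. Hence $H_2'/L(X_2)$ and $H_2-H_2'$ have no pole there. The same holds with $\alpha^{-1}$ in place of $\alpha$.

Up to monomials, $H_2$ and $H_3$ therefore have denominators
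$$(1-Y_2)\,Q\,\Delta/(1-Y_1^3)\qquad\text{and}\qquad L(X_3)^{-1}(1-Y_2^3)\,Q\,(1-ZU^2)(1-\mu ZU+Z^2U^2).$$
These are polynomials with constant term 1 in $(X_2,Y_2)$ and in $(X_3,Y_3)$ respectively. It remains to exclude poles on the coordinate axes.

- The valuation of $X_2=0$ is that of $X_1=0$, where $H$ is regular.
- The valuation of $Y_2=0$ is that of $Y_3=0$, and gives both $u$ and $z$ order 1. Here $\Delta$ has order $-3$ and $\Delta H$ has order at least $-2$. Since $Y_1$ has order $-1$, both $H_2$ and $H_3$ are regular.
- On $X_3=0$ we let $u\to0$ with $z$ fixed. Then $\Delta\sim-Z^3U^{-4}$ and $P'\sim Z^2U^{-2}$. The leading term of $H$ comes from $(B_0+zB_1)e_1$ and equals $(1-Tz)tu^4/Z$. So the leading term of $H_2$ is $X_2^{-2}+Y_2$, and that of $H_3$ is $1+Y_3$.

The denominators left after these cancellations are congruent to 1 modulo $X_1$, $Y_2$ and $X_3$ respectively. This gives the polynomiality in (1)–(3) and the degree bound in (3).

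The degree bounds in (1) and (2) hold because $H_2$ and $H_3$ are power series, while $X_1^iY_1^j$ is proportional to $X_2^iY_2^{i-j}$ and $X_2^iY_2^j$ to $X_3^{2j-i}Y_3^j$. The coefficient bounds follow from rationality and $q^{-1}\le|\alpha|\le q$. ∎

**Lemma 4.3.** *(a) At $U=t$,*
$$\frac{(A_0+zA_1)+t\lambda(B_0+zB_1)}{\Delta}=\frac{e_0(z)}{1-tz^3},$$
*where $e_0(z)$ means $e_0$ with $u$ replaced by $z$.*

*(b) At $Y_1=T$, with $V=TU$,*
$$(1-T)H_1'=\frac{1-V^4}{(1-V^4/T)(1-\mu V+V^2)(1-\lambda V+V^2)} .$$

*Proof.* (a) It suffices to show that, for $\nu=t+t^{-1}$,
$$\binom{A_0+t\lambda B_0}{A_1+t\lambda B_1}=(1-TZ)(1-t\mu Z+TZ^2)\binom{1+\lambda Z/t}{t\lambda+Z}.$$
We may compute at $U=t^{-1}$, where $\Pi\binom1{t\lambda}=0$. By the proof of Lemma 4.1, the left side vanishes at $Z=T^{-1}$ and at $Z=t^{-1}\alpha^{\pm3}$. Both sides have degree 4 in $Z$, constant term $(1,t\lambda)$, and leading coefficient $-(t^3\lambda,T^2)$. So they agree.

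(b) Here $Z=TV^2$. After multiplying by $Q\Delta$, the claim is the polynomial identity
$$\begin{aligned}&A_0p_0+B_0p_2+T(A_1p_1+B_1p_3)+T^2R_+nQ\\&\quad=(1+T+T^2)(1-V^4)(1-T^2\mu V+T^4V^2)(1+\lambda V+\lambda_2V^2+\lambda V^3+V^4).\end{aligned}$$
Both sides have degree 5 in $\lambda$, with leading coefficient $-(1+T+T^2)(1-V^4)T^2V^3$. By Lemma 4.1(b), the left side vanishes at the three roots of $1-T^2\mu V+T^4V^2$.

The other two roots are given by $\alpha V=\omega$, with $\omega$ a primitive cube root of unity. There (4.3) applies, in case (b) with $U$ replaced by $U^{-1}$. With $b=\alpha^{-2}$ we have
$$Z=T\omega^2b,\quad c=1+T\omega^2/b+\omega b/T,\quad\delta=T\omega^2+b,\quad Tn=T-\omega^2b,$$
$$(p_0,Tp_1,p_2,Tp_3,Q)=(b-\omega)\big(\omega,\ -1,\ T-1-T\omega^2/b,\ T\omega-\omega+\omega^2b,\ b^{-1}-\omega b\big).$$
Substitute these, and divide by $R_+(b-\omega)$. The coefficient of each of $b^{-1},1,b,b^2$ is then a multiple of $1+\omega+\omega^2=0$. ∎

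## 5. Test vectors

Fix $v\notin S$ and put $u=q^{-x}$. For a Laurent series $e=\sum e(r)u^r$, write
$$e[a]=\beta_v(a)\sum_{r\equiv v(a)\ (3)}e(r)u^r.$$

**Lemma 5.1.** *There are families $\xi_0,\xi_1,\xi_2\in\pi_v\otimes\Theta_v\otimes\mathcal V_v(x)$, each a combination of flat families with coefficients in $\mathbb C[U^{\pm1}]$, such that:*

1. *$\Psi_v(a;\xi_i)=e_i[a]$;*
2. *$M_v\xi_i(x)=\frac{\zeta_v(6x)}{\zeta_v(6x+1)}\xi_i(-x)$;*
3. *at $x=1/6$, the operator $M_v$ kills $\xi_1-t\lambda\xi_0$ and $\xi_2$.*

*Proof.* Let $\mathcal I\subset K_v$ be the standard Iwahori subgroup. Consider sections that are left $\mathbf a(\mathcal O_v^\times)$-invariant and right $\mathcal I$-invariant. By (2.1) they are supported where $f^\circ$ is. So they are spanned by $f^\circ$ and the section $f^{\rm St}$ equal to 1 on $\mathcal I$ and to $-T$ on $K_v\smallsetminus\mathcal I$.

The operator $M_v$ preserves this space, and it preserves the condition that the average over $K_v$ vanishes. By (2.1),
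$$M_vf(1)=f(\mathbf w)+(1-T)\frac{U^2}{1-U^2}f(1).$$
Hence $M_vf^{\rm St}=\frac{U^2-T}{1-U^2}f^{\rm St}$. Therefore $f^\natural=(U^{-1}-TU)f^{\rm St}$ satisfies (2), and $M_v$ kills it at $x=1/6$.

For $f$ in this space,
$$\Psi_v(a)=\sum_{c\in a\varpi^{3\mathbb Z}}|c|^{x-1/2}\int_{K_v}(WW')(\mathbf a(c)k)f(k)\,dk .\tag{5.1}$$
So $\xi_0=W^\circ\otimes W'^\circ\otimes f^\circ$ gives $e_0$.

The vector $W_1=\mathbf a(\varpi^{-1})W^\circ$ is $\mathcal I$-invariant. For $r=v(c)\ge0$, the value $W_1(\mathbf a(c)k)$ is $t^{r-1}\lambda_{r-1}$ if $k\in\mathcal I$, and is $t^{r+1}\lambda_{r+1}$ otherwise. Thus $t(q+1)W_1\otimes W'^\circ\otimes f^{\rm St}$ gives $\Sigma_{-1}-T\Sigma_1$. Since $\Sigma_{-1}+\Sigma_1=\lambda e_0$,
$$(1+T)e_1=T\lambda\nu e_0+(U^{-1}-TU)(\Sigma_{-1}-T\Sigma_1).$$
We therefore take
$$\xi_1=(1+T)^{-1}\big(T\lambda\nu\,\xi_0+t(q+1)W_1\otimes W'^\circ\otimes f^\natural\big).$$
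At $U=t$ the coefficient of $\xi_0$ is $t\lambda$, as (3) requires.

Finally, let
$$W_2=\sum_{b\bmod\varpi}\psi(b/\varpi)\,\mathbf n(b)\mathbf a(\varpi)W^\circ,\qquad W_2'=\sum_{b\bmod\varpi}\psi(-b/\varpi)\,\mathbf n(b)\mathbf a(\varpi)W'^\circ .$$
Both are fixed by the principal congruence subgroup of level $\varpi$, and their product is right $N(\mathcal O_v)$-invariant. On the torus, each is a non-zero multiple of the characteristic function of $\varpi^{-1}(1+\varpi\mathcal O_v)$. So (5.1), with $f|_{K_v}=1_{\mathcal I}$, gives a non-zero multiple of $u^{-1}$.

With $f=f^\circ$, (5.1) gives zero, for the following reason. By (2.1), $\mathbf a(\varpi)W'^\circ$ transforms under the opposite Iwahori subgroup by a non-trivial cubic character. It therefore generates an irreducible representation of $G(\mathbb F_q)$ of dimension $q+1$. But $W_2$ generates only representations of dimensions 1 and $q$.

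Since $1_{\mathcal I}$ is a combination of $f^\circ$ and $f^{\rm St}$, we can take $\xi_2$ to be a constant multiple of $W_2\otimes W_2'\otimes f^\natural$. ∎

## 6. Squares of cubic Gauss sums

Put $\gamma(d)=\prod_{v\notin S}\gamma_v(d)$.

**Lemma 6.1.** *Let $m,r\in\mathcal O_S\smallsetminus0$ with $r\mid m^\infty$, and let $\Phi$ be a function on $\mathcal A$ with $|\Phi|\le1$. Then*
$$\Big(w-\frac23\Big)\sum_{\substack{d\in\mathcal R\ \mathrm{squarefree}\\(d,m)=1}}\Phi(d)\gamma(d)^2\Big(\frac rd\Big)_3|d|^{-w}$$
*continues holomorphically to $\Re w>1/2$. It is $\ll|m|^{O(1)}$ there, locally uniformly in $w$.*

*Proof.* Put $g_6(r,d)=\sum_{b\bmod d}(b/d)_6\prod_{v\notin S}\psi_v(rb/d)$. For a function $\Phi$ on $F_S^\times/F_S^{\times6}$, put
$$\mathcal K_m(r,\Phi)=\sum_{d\in(\mathcal O_S\smallsetminus0)/\mathcal O_S^{\times6},\ (d,m)=1}\Phi(d)g_6(r,d)|d|^{-w-1/2}.$$
We use Kubota's theorem ([Ku], [KP, Ch. II]): *$(w-\frac23)\mathcal K_1(r,\Phi)$ is holomorphic for $\Re w>1/2$, and is $\ll|r|^{O(1)}\max|\Phi|$ locally uniformly.* Indeed, $\mathcal K_1$ is the Dirichlet series in the $r$-th Fourier coefficient of an Eisenstein series on the sixfold cover. The poles of that series in this half-plane come from $\zeta^S(6w-3)/\zeta^S(6w-2)$, and the bound expresses its moderate growth.

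We first impose coprimality. Let $\varpi\nmid mr$ be a prime element of norm $q$, and let $0\le a\le5$. The sum $g_6(r\varpi^a,\varpi^l)$ vanishes unless $l\in\{0,a+1\}$. Twisted multiplicativity and reciprocity give
$$\mathcal K_m(r\varpi^a,\Phi)=\mathcal K_{m\varpi}(r\varpi^a,\Phi)+\frac{g_6(r\varpi^a,\varpi^{a+1})}{q^{(a+1)(w+1/2)}}\,\mathcal K_{m\varpi}(r\varpi^{a'},\Phi').$$
Here $0\le a'\le5$, and $\Phi\mapsto\Phi'$ is a linear isometry for the supremum norm. For $\Re w>1/2$ the fraction has modulus at most $q^{-1/2}$. So this finite linear system has a holomorphic inverse of norm at most 4. By induction on the primes of $m$, Kubota's theorem extends to $\mathcal K_m(r,\Phi)$ for $r\mid m^\infty$, with bound $|m|^{O(1)}$.

Now let $\chi$ and $\rho$ be cubic and quadratic characters of $\mathbb F_q^\times$. The Hasse–Davenport relation for their Gauss sums gives
$$g(\chi)^2/q=\bar\chi(4)\,g(\bar\chi\rho)/g(\rho).$$
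Multiply this over $v\mid d$, using the additive characters $\psi_v(\cdot/d)$. The product of the factors $\bar\chi(4)$ depends only on the class of $d$ in $F_S^\times/F_S^{\times6}$, by reciprocity. So does the product of the normalized quadratic Gauss sums, by Weil's product formula.

Thus, for squarefree $d$ and the appropriate sextic symbol, $\gamma(d)^2$ is $g_6(1,d)|d|^{-1/2}$ times a function of that class. For $(r,d)=1$ we have $(r/d)_3\,g_6(1,d)=g_6(r^e,d)$ for a fixed $e\in\{2,4\}$, and this vanishes unless $d$ is squarefree. So the series in the lemma has the form $\mathcal K_m$. ∎

## 7. The double Dirichlet series

For $v\notin S$, let $H_v$ be (4.2) with $u=q_v^{-x}$ and $z=q_v^{-y}$. Then $X_\ell=q_v^{-s_\ell}$ and $Y_\ell=q_v^{-w_\ell}$, where
$$(s_1,w_1)=(\tfrac12+x,\ \tfrac12+y-2x),\quad(s_2,w_2)=(\tfrac12+y-x,\ 1-w_1),\quad(s_3,w_3)=(1-s_2,\ \tfrac12+y).$$
Let $H_v[a,k]$ be $\beta_v(a)\overline{\beta_v(k)}$ times the sum of those terms $u^rz^j$ of $H_v$ with $(r,j)\equiv(v(a),v(k))\pmod3$. For functions $\Phi,\Phi'$ on $\mathcal A$, define
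$$\mathcal D(x,y;\Phi,\Phi')=\sum_{a,k\in F^\times/F^{\times3}}\Phi(a)\Phi'(k)\prod_{v\notin S}H_v[a,k].$$

**Proposition 7.1.** *There is $C>1$ such that $(y-2x-\frac12)(y-\frac16)\mathcal D$ continues holomorphically to*
$$\{\Re x>C,\ \Re y>C\}\ \cup\ \{\Re(x-y)>C,\ \Re y>0\}.$$
*It has polynomial growth in $\Im x$, locally uniformly in $\Re x$ and $y$. If $\Phi$ satisfies (2.4), then for fixed $x$*
$$\mathop{\rm Res}_{y=2x+1/2}\mathcal D=\kappa\,L^S(1+3x,\mathrm{sym}^3\pi)\frac{\zeta^S(3+12x)}{\zeta^S(4+12x)}\sum_{a\in\mathcal A}\Phi(a)\Phi'(a).\tag{7.1}$$

*Proof.* For $m,k\in\mathcal R$, put
$$h_\ell(m,k)=\prod_{v\notin S}h_\ell(v(m),v(k)),\qquad\chi_m^\circ(k)=\prod_{v\notin S,\ 3\mid v(m)}(m,k)_v .$$
Write $a=mk$. On the support given by Lemma 4.2(4), formula (2.2) yields
$$\beta_v(mk)\overline{\beta_v(k)}=\begin{cases}(m,k)_v=(k,m)_v(m,k)_v^{-1}&\text{if }3\mid v(m),\\(k,m)_v\gamma_v(m)&\text{otherwise.}\end{cases}$$
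Put $\Phi_1(m,k)=\Phi(mk)\Phi'(k)(k,m)_S^{-1}$. By Hilbert reciprocity,
$$\mathcal D=\sum_{m,k\in\mathcal R}\Phi_1(m,k)\,\gamma(m)\overline{\chi_m^\circ(k)}\,h_1(m,k)|m|^{-s_1}|k|^{-w_1}.\tag{7.2}$$
This series, and the series (7.3) and (7.4) below, converge absolutely when both of their variables have real part greater than some $C_0>1$.

*Step 1: the sum over $k$.* Fix $m$. After summing over units, $\Phi_1(m,k)$ becomes a combination of the values $\omega(k\mathcal O_S)$. Here $\omega$ runs over the finite group of Hecke characters with $\omega^3=1$ that are unramified outside $S$.

By Lemma 4.2(1), the corresponding sum over $k$ is $L^S(w_1,\omega\bar\chi_m)$ times polynomial factors at $v\mid m$. On $|\Re w_1|\le C_0+2$, its product with $w_1-1$ is $\ll(|m|(1+|w_1|))^{O(1)}$. So $(w_1-1)\mathcal D$ continues across this strip when $\Re s_1$ is large.

Now apply the functional equation of $L^S(w_1,\omega\bar\chi_m)$.

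- A place $v\notin S$ with $3\nmid v(m)$ contributes $\overline{\gamma_v(m)}\,\omega(\varpi_v)Y_1/t$.
- At the other places outside $S$, the Euler factor is replaced by its dual.

This is exactly the passage from $H_1$ to $H_2$, and the root numbers cancel $\gamma(m)$. Hence
$$\mathcal D=\sum_{m,d\in\mathcal R}\Phi_2(m,d)\,\chi_m^\circ(d)\,h_2(m,d)|m|^{-s_2}|d|^{-w_2}.\tag{7.3}$$
Here $\Phi_2$ is a function on $\mathcal A^2$ built from the characters $\omega$ and the gamma factors at $S$. It is holomorphic and of polynomial growth in $w_1$ for $\Re w_1<0$.

*Step 2: the sum over $m$.* By Lemma 4.2(4) and reciprocity, $\chi_m^\circ(d)=\chi_d^\circ(m)(d,m)_S$ whenever $h_2(m,d)\ne0$. Fix $d$. By Lemma 4.2(2), the sum over $m$ is a combination of the entire functions $L^S(s_2,\pi\otimes\omega\chi_d)$, times polynomial factors at $v\mid d$. So $\mathcal D$ continues across $|\Re s_2|\le C_0+2$ when $\Re w_2$ is large.

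In the functional equation, a place $v\notin S$ with $3\nmid v(d)$ contributes $\gamma_v(d)^2\omega(\varpi_v)^2X_2^2/T$. This is the passage from $H_2$ to $H_3$, so
$$\mathcal D=\sum_{m,d\in\mathcal R}\Phi_3(m,d)\,\gamma(d)^2\,\overline{\chi_d^\circ(m)}\,h_3(m,d)|m|^{-s_3}|d|^{-w_3}.\tag{7.4}$$
Here $\Phi_3$ is a function on $\mathcal A^2$, holomorphic and of polynomial growth for $\Re w_1<0$ and $\Re s_2<0$.

The three regions of absolute convergence and the two strips overlap consecutively. For large $C$ they cover $\{\Re x>C,\ \Re y>C\}$.

*Step 3: the sum over $d$.* Fix $m$ in (7.4), and write $d=d_1d_2$ with $d_1\mid m^\infty$ and $(d_2,m)=1$. By Lemma 4.2(3), $|d_1|\le|m|^{O(1)}$ and $d_2$ is squarefree.

By (2.2) and reciprocity, the coefficient depends on $d_2$ through $\gamma(d_2)^2(r/d_2)_3$ times a function on $\mathcal A$, for some $r\mid m^\infty$. Lemma 6.1 now continues $(w_3-\frac23)\mathcal D$ to $\Re w_3>1/2$ when $\Re s_3$ is large. This gives the second region.

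*Step 4: the residue.* A pole at $w_1=1$ occurs in Step 1 only if $3\mid v(m)$ for all $v\notin S$. Then $m$ is a unit modulo cubes, and (2.4) gives
$$\Phi(mk)\prod_{v\notin S}(m,k)_v=\Phi(k).$$
These terms therefore sum to
$$\frac{|\mathcal U|^2}{|\mathcal A|}\sum_{a\in\mathcal A}\Phi(a)\Phi'(a)\prod_{v\notin S}H'_{1,v},$$
plus Euler products twisted by non-trivial $\omega$, which have no pole. Lemma 4.3(b), with $V=q_v^{-1-3x}$, gives (7.1). ∎

## 8. Proof of Theorem 1

Put
$$\Phi_x=\Psi_S(\cdot\,;f_x),\qquad\tilde\Phi_x=\Psi_S(\cdot\,;M_Sf_x),\qquad\Phi'_y=\overline{\Phi_{\bar y}},$$
$$\mathcal F(x,y)=\zeta^S(6x+1)\,\mathcal D(x,y;\Phi_x,\Phi_y').$$
The function $\Phi_x$ is holomorphic for $\Re x>-1/5$. The function $\tilde\Phi_x$ is holomorphic for $\Re x<1/5$, apart from the poles of $M_S$. Both satisfy (2.4).

Let $x_0>C+2$; it will be fixed below. Choose an entire function $p$, of polynomial growth in vertical strips, such that:

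- $p(\frac16)\ne0$ and $p(0)=p(-\frac16)=0$;
- $p(x)M_Sf_x$ is holomorphic and of polynomial growth on $|\Re x|\le x_0$.

A product of linear factors and factors $1-q_v^{-6x}$ will do.

**The functional equation in $x$.** Let $H_{v,j}(u)$ be the coefficient of $z^j$ in $H_v$. Then
$$\mathcal D(x,y;\Phi_x,\Phi'_y)=\sum_{k\in\mathcal R}\Phi'_y(k)\prod_{v\notin S}\overline{\beta_v(k)}\;|k|^{-y}D_k(x),$$
where
$$D_k(x)=\sum_{a\in F^\times/F^{\times3}}\Phi_x(a)\prod_{v\notin S}H_{v,v(k)}[a].$$
By (4.2), $H_{v,j}$ is a combination of $e_0,e_1,e_2$ with coefficients in $\mathbb C[\nu]$, and $H_{v,0}=e_0$. By Lemma 5.1(1), $D_k$ is therefore a global integral (2.3), formed with the same combinations of $\xi_0,\xi_1,\xi_2$. In particular, $D_1$ has residue $\mathcal P=\mathcal P(\phi,\theta_1,\theta_2)$ at $x=1/6$.

Lemma 5.1(2) and $E(f)=E(Mf)$ give
$$\zeta^S(6x+1)D_k(x)=\zeta^S(6x)\tilde D_k(x).$$
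Here $\tilde D_k$ is defined like $D_k$, with $\tilde\Phi_x$ in place of $\Phi_x$ and with $u=q_v^{x}$.

It follows that $(x-\frac16)p(x)\zeta^S(6x+1)D_k(x)$ is holomorphic on $|\Re x|\le C+2$. It has finite order there, by the Maass–Selberg relations and the rapid decay of cusp forms. On the two boundary lines, absolute convergence bounds it by $|k|^{C'}(1+|x|)^{O(1)}$, with $C'$ independent of $p$. By Phragmén–Lindelöf, this bound holds throughout the strip.

Fix $y_0>C'+2C+C_0+10$. For $\Re y>y_0$, the sum over $k$ continues $p(x)\mathcal F(x,y)$ across the strip, with at most a simple pole at $x=1/6$. For $\Re x<-C$ it satisfies
$$\mathcal F(x,y)=\zeta^S(6x)\,\mathcal D(-x,y;\tilde\Phi_x,\Phi'_y).\tag{8.1}$$

**Two residues.** By Lemma 5.1(3), the residue of $D_k$ at $x=1/6$ is found by replacing $(\xi_0,\xi_1,\xi_2)$ by $(\xi_0,t\lambda\xi_0,0)$ at each place. Apply Lemma 4.3(a). Since the coefficients of $e_0$ are real,
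$$\rho_1(y):=\mathop{\rm Res}_{x=1/6}\mathcal F=\zeta^S(2)\,\mathcal P\,\zeta^S(3y+\tfrac12)\,\overline{D_1(\bar y)}.$$
By (8.1) and (7.1), the residue at $x_1=\frac14-\frac y2$ is
$$\rho_2(y)=\frac\kappa2\,\zeta^S(\tfrac32-3y)\frac{\zeta^S(6y)}{\zeta^S(6y+1)}L^S\Big(\frac14+\frac{3y}2,\mathrm{sym}^3\pi\Big)\sum_{a\in\mathcal A}\tilde\Phi_{x_1}(a)\Phi'_y(a).$$
Both expressions are meromorphic for $\Re y>1/10$. Put $\Xi=\sum_a\tilde\Phi_{1/6}(a)\overline{\Phi_{1/6}(a)}$. As $y\to\frac16$,
$$(y-\tfrac16)^2\rho_1(y)\to\frac\kappa3\zeta^S(2)|\mathcal P|^2,\qquad(y-\tfrac16)^2\rho_2(y)\to-\frac{\kappa^3}{36\zeta^S(2)}L^S(\tfrac12,\mathrm{sym}^3\pi)\,\Xi .\tag{8.2}$$

**Cancellation.** Take $x_0=y_0+C+2$ and $h(x,y)=e^{x^2}p(x)(4x+1-2y)$. For $y_0<\Re y<y_0+1$, the residue theorem gives
$$\frac1{2\pi i}\Big(\int_{(x_0)}-\int_{(-x_0)}\Big)h(x,y)\mathcal F(x,y)\,dx=h(\tfrac16,y)\rho_1(y)+h(x_1,y)\rho_2(y).$$
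The only other possible pole, at $x=\frac y2-\frac14$, is cancelled by $h$.

By Proposition 7.1 and (8.1), the left side continues to $\frac1{10}<\Re y<y_0+1$ with at most a *simple* pole at $y=\frac16$. At that point $x_1=\frac16$, and $h(\frac16,\frac16)\ne0$. So the two limits in (8.2) sum to zero:
$$|\mathcal P|^2=\frac{\kappa^2}{12\,\zeta^S(2)^2}\,L^S(\tfrac12,\mathrm{sym}^3\pi)\,\Xi .$$

By Lemmas 3.1 and 3.2,
$$I_S:=\int_{G_S}\langle g\phi,\phi\rangle\langle g\theta_1,\theta_1\rangle\overline{\langle g\theta_2,\theta_2\rangle}\,dg=\tfrac23\kappa^2L^S(1,\mathrm{Ad}\,\pi)\,\Xi .$$
Returning to the Tamagawa measure divides $|\mathcal P|^2$ by $\zeta^S(2)^2$ and $I_S$ by $\zeta^S(2)^3$. We obtain
$$|\mathcal P|^2=\frac18\,\frac{L^S(\frac12,\mathrm{sym}^3\pi)}{\zeta^S(2)L^S(1,\mathrm{Ad}\,\pi)}\,I_S .$$
Together with (3.4), this is Theorem 1. ∎

## 9. Proof of Theorem 2

We drop $v$ from the notation and write $\varepsilon=\varepsilon(\frac12,\mathrm{sym}^3\pi)$.

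**Principal series.** This case includes all archimedean places, and here $\varepsilon=1$. Neither factor on the right of (3.2) vanishes identically. To see this, choose Whittaker functions compactly supported on the torus for which the torus integral is non-zero, and then choose the section. So $I\not\equiv0$.

**Special representations.** Let $\pi=\mathrm{St}\otimes\chi$ with $\chi^2=1$. Then $\varepsilon=-1$ exactly when $\chi=1$. Realize $\pi$ as the subrepresentation at $s=1$ of the principal series in (3.2).

By the Cartan decomposition and the asymptotics of matrix coefficients, the left side of (3.2) is a finite sum plus geometric series with ratios $\pm q^{1-3s}$ and $\pm q^{3s-2}$. At $s=1$, the coefficients of the latter vanish when $\varphi\in\pi$. So (3.2) remains true at $s=1$ for $\varphi\in\pi$, with the second factor defined by continuation. That factor is regular and, as above, not identically zero.

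The first factor vanishes for all $\varphi\in\pi$ exactly when the form $\int(W_1'\overline{W_2'})(\mathbf a(c))\chi(c)\,d^\times c$ is $\tilde G$-equivariant with character $\chi\circ\det$. This holds for $\chi=1$, where the form is the inner product. It fails for $\chi\ne1$, because $\Theta$ and $\Theta\otimes\chi$ have different Jacquet modules.

**Supercuspidal representations.** Write $\pi=\text{c-Ind}_J^G\varrho$ with $J$ compact and open. For genuine representations $X,X'$ of finite length, put
$$m(X,X')=\dim\mathrm{Hom}_G(\pi\otimes X\otimes\overline{X'},\mathbb C)=\dim(\varrho\otimes X\otimes\overline{X'})^J,$$
and let $m=m(\Theta,\Theta)$. By the projectivity of $\pi$ and Schur orthogonality, $I\not\equiv0$ if and only if $m\ne0$. We show that $m=(1+\varepsilon)/2$, by a character computation in the style of Prasad and Waldspurger.

Let $\mathcal V$ be the complex conjugate of $\mathcal V_v(\frac16)$. It has $\Theta$ as a quotient. It is induced from a representation of the covering torus of some dimension $d$, and it has $d$ independent Whittaker functionals.

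The restriction $\pi|_B$ is compactly induced from a non-trivial character of $N$. Frobenius reciprocity therefore gives $m(\Theta,\mathcal V)=m(\mathcal V,\Theta)=d$ and $m(\mathcal V,\mathcal V)=d^2$. In particular $m$ is finite. For the virtual representation $X=d\,\Theta-\mathcal V$, bi-additivity gives
$$m(X,X)=d^2(m-1).$$

In a local character expansion at 1, the coefficient of the regular nilpotent orbit is the dimension of the space of Whittaker functionals ([KP, §I.5], [Pt]). For $X$ this is zero. So the character $\chi_X$ is constant near 1, and hence locally constant on all of $\tilde G$. Consequently
$$m(X,X)=\mathrm{vol}(J)^{-1}\int_J\chi_\varrho|\chi_X|^2.$$

The orbital integrals of $\mathrm{vol}(J)^{-1}\chi_\varrho 1_J$ vanish at split regular elements and equal $\chi_\pi$ at elliptic ones. At elliptic elements $\chi_X=d\chi_\Theta$. Weyl's integration formula gives
$$m-1=\sum_{\mathsf T}\frac12\int_{\mathsf T}D(g)\chi_\pi(g)|\chi_\Theta(g)|^2\,dg .$$
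Here $\mathsf T$ runs over the classes of elliptic tori, each of mass 1, and $D$ is the absolute value of the Weyl discriminant.

Cubing is injective on $\mathsf T$, because $\mu_3\subset F$. The character identity of the metaplectic correspondence [Fl, FK] matches $\Theta$ with the trivial representation. It says that on elliptic elements $\chi_\Theta$ is supported on cubes, and that
$$D(g^3)|\chi_\Theta(g^3)|^2=c\,D(g),$$
with $c>0$ independent of $g$ and $\mathsf T$.

Let $\pi'$ be the Jacquet–Langlands transfer of $\pi$ to the compact inner form $G'$, so that $\chi_\pi=-\chi_{\pi'}$ on elliptic elements. Weyl's formula on $G'$ yields
$$m=1-c'\int_{G'}\chi_{\pi'}(g^3)\,dg\qquad\text{for some }c'>0 .$$
The integral is the trace of a 3-cycle on $(\pi'^{\otimes3})^{G'}$. By Prasad's theorem [Pr1, Pr2], this space has dimension
$$\frac{1-\varepsilon(\frac12,\pi\times\pi\times\pi)}2=\frac{1-\varepsilon}2.$$
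A 3-cycle acts trivially on a one-dimensional representation of $S_3$. Hence $m=1-c'(1-\varepsilon)/2$. Since $m$ is a non-negative integer, $m=(1+\varepsilon)/2$. ∎

Corollary 3 follows at once from Theorems 1 and 2.

## 10. Proof of Corollary 4

Let $\mathfrak p=(\sqrt{-3})$ and $\psi_\infty(z)=e^{2\pi i(z+\bar z)}$. The forms $\phi$ and $\theta$ correspond to pure tensors in $\pi$ and $\Theta$ that are spherical away from $\mathfrak p$. Passing from the Tamagawa measure to the probability measure doubles the ratio in the corollary. By Theorem 1 and (3.4), this ratio is
$$\frac{J_\infty J_{\mathfrak p}}{4\,\zeta_\infty(2)\zeta_F(2)}\,\frac{\Lambda(\frac12,\mathrm{sym}^3\pi)}{\Lambda(1,\mathrm{Ad}\,\pi)},\qquad J_v=\frac{\zeta_v(2)L(1,\mathrm{Ad}\,\pi_v)}{L(\frac12,\mathrm{sym}^3\pi_v)}I_v,$$
where $I_v$ is formed with unit vectors.

At infinity, the triplication formula shows that $\int_0^\infty K_{1/3}(4\pi r)^2r^{2s-1}dr$ is a constant times
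$$(2\pi)^{-2s}3^{-3s}\,\Gamma(s)\Gamma(3s-1)/\Gamma(2s).$$
So $r_\infty(s)=27^{1-s}r_\infty^\circ(s)$, and (3.3) gives $J_\infty=27$. Put $c_\phi=3^{9/2}J_{\mathfrak p}$. Since $\zeta_\infty(2)=1/2\pi^2$, this is the stated formula.

Now suppose $\phi$ has full level. Write $r_{\mathfrak p}(s)=81^{s-1}r^\circ_{\mathfrak p}(s)\rho(s)$. Then $\rho$ is rational in $3^{-s}$, and $\rho(1)=1$. The poles of $r_{\mathfrak p}$ are at most simple and satisfy $3^{1-3s}=1$. So the poles of $\rho$ lie on $\Re s=0$.

The functional equation of the Rankin–Selberg transform [Za] of $|\theta|^2$ against the level one Eisenstein series gives $\rho(s)=\rho(1-s)$. Hence $\rho$ has no poles, and is a Laurent polynomial in $3^{-s}$.

At every cusp, the Fourier expansion of $\theta$ has frequencies in $\mathfrak p^{-4}$ ([Pa]; see also [DR, Appendix A]). So $\rho$ is bounded as $\Re s\to+\infty$, and by symmetry $\rho=1$. Since $o_{\mathfrak p}=3^{-1/2}$, formula (3.3) gives $J_{\mathfrak p}=3^{-9/2}$, that is, $c_\phi=1$. ∎
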